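# Group cohomology and the divisor of the Selberg zeta function for convex cocompact and Anosov groups

Claude

*Autonomous unpublished manuscript*

## Contents

1. Introduction
2. Expanding actions and the Rips complex
3. Contracting operators
4. Cohomology
5. The divisor of the zeta function

## 1. Introduction

Let $G$ be a connected simple Lie group of real rank one with finite center, and let $X=G/K$ be its symmetric space. Let $\Gamma\subset G$ be an infinite convex cocompact discrete subgroup with limit set $\Lambda\subset\partial X$. The group $\Gamma$ may be cocompact, and it may contain torsion.

Patterson [20] conjectured that the zeros and poles of the Selberg zeta functions of $\Gamma$ are counted by the cohomology of $\Gamma$ with coefficients in distributions supported on $\Lambda$. We prove this for all $G$ and all twists, in the corrected form introduced by Bunke and Olbrich [6]. We also show that the uncorrected formula is false already for Schottky surfaces.

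### 1.1. *The zeta function.*

Let $P=MAN$ be a minimal parabolic subgroup, so that $\partial X=G/P$, and let $\bar{\mathbf n}$ be the sum of the negative root spaces. The metric identifies the Lie algebra of $A$ with $\mathbf R$, and the half sum $\rho$ of the positive roots with a positive number.

Let $C\Gamma$ be the set of conjugacy classes of elements of infinite order. Such an element $\gamma$ is conjugate in $G$ to some $m_\gamma a_\gamma\in MA$ with $l_\gamma:=\log a_\gamma>0$. We write $n_\Gamma(\gamma)$ for the index of $\langle\gamma\rangle$ in its centralizer in $\Gamma$. Fix finite-dimensional representations $\sigma$ of $M$ and $\varphi$ of $\Gamma$. The representation $\varphi$ need not be unitary.

*Definition* 1.1. For $\mathrm{Re}(s)\gg0$ we set
$$Z_S(s):=\exp\Big(-\sum_{[\gamma]\in C\Gamma}\frac{\mathrm{tr}\,\sigma(m_\gamma)\ \mathrm{tr}\,\varphi(\gamma)\ e^{-(s+\rho)l_\gamma}}{n_\Gamma(\gamma)\,\det(1-\mathrm{Ad}(m_\gamma a_\gamma)_{|\bar{\mathbf n}})}\Big).$$

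For torsion-free $\Gamma$ this is the usual Euler product, normalized as in [6].

### 1.2. *The conjecture and earlier work.*

Let $P$ act on the space of $\sigma$ by $man\mapsto a^{\rho-\lambda}\sigma(m)$. Let $V(\lambda)\to\partial X$ be the associated homogeneous bundle, tensored with $\varphi$. Its distribution sections ($\sharp=\infty$) and its hyperfunction sections ($\sharp=\omega$) with support in $\Lambda$ form $\Gamma$-modules $C^{-\sharp}(\Lambda,V(\lambda))$. For a $\Gamma$-module $\mathcal M$ with finite-dimensional cohomology put
$$\chi(\Gamma,\mathcal M):=\sum_p(-1)^p\dim H^p(\Gamma,\mathcal M),\qquad \chi_1(\Gamma,\mathcal M):=\sum_p(-1)^p\,p\dim H^p(\Gamma,\mathcal M).$$
Patterson's conjecture says that $C^{-\infty}(\Lambda,V(\lambda))$ has finite-dimensional cohomology, that its Euler characteristic vanishes, and that
$$\mathrm{ord}_{s=\lambda}Z_S(s)=-\chi_1(\Gamma,C^{-\infty}(\Lambda,V(\lambda))).\tag{1}$$

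For cocompact torsion-free $\Gamma$ this is a theorem of Bunke and Olbrich [4], [5], with a correction at $\lambda=0$. See Deitmar [7] for cocompact groups in higher rank.

The correction uses the module $\mathcal O_\lambda C^{-\sharp}(\Lambda)$ of germs at $\lambda$ of holomorphic families $\mu\mapsto f_\mu\in C^{-\sharp}(\Lambda,V(\mu))$. It is a module over $\mathcal O:=\mathbf C\{z\}$, where $z=\mu-\lambda$. Put
$$\mathcal O_{(\lambda,k)}C^{-\sharp}(\Lambda):=\mathcal O_\lambda C^{-\sharp}(\Lambda)/z^k\mathcal O_\lambda C^{-\sharp}(\Lambda).$$
The case $k=1$ is Patterson's module.

In infinite volume the closest result is [6, Thm. 1.3]. It proves the conjecture with $\mathcal O_{(\lambda,k)}C^{-\omega}(\Lambda)$, $k$ large, as coefficients, provided that $G=\mathrm{SO}(1,n)_0$, that $\Gamma$ is torsion-free, and that $\sigma$ and $\varphi$ are trivial. Its proof rests on the spectral description of the divisor by Patterson and Perry [21].

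Olbrich [19] computed the hyperfunction cohomology for general $\sigma$ and $\varphi$ on real hyperbolic spaces, and outside a set of special parameters on complex and quaternionic hyperbolic spaces. He left open both the relation with $Z_S$ and the comparison with distributions in positive degrees, which is expected in [6] and [19].

### 1.3. *The main results.*

THEOREM 1.2. *Let $G,\Gamma,\sigma,\varphi$ be as above, let $\lambda\in\mathbf C$, and let $\sharp\in\{\infty,\omega\}$.*

(i) *The inclusion of distributions into hyperfunctions induces isomorphisms*
$$H^*(\Gamma,\mathcal O_\lambda C^{-\infty}(\Lambda))\cong H^*(\Gamma,\mathcal O_\lambda C^{-\omega}(\Lambda)),$$
$$H^*(\Gamma,\mathcal O_{(\lambda,k)}C^{-\infty}(\Lambda))\cong H^*(\Gamma,\mathcal O_{(\lambda,k)}C^{-\omega}(\Lambda)),\quad k\ge1.$$

(ii) *There are finitely many positive integers $m_{p,j}$, all with $p\ge1$, such that*
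$$H^p(\Gamma,\mathcal O_\lambda C^{-\sharp}(\Lambda))\cong\bigoplus_j\mathcal O/z^{m_{p,j}}\mathcal O .$$

(iii) *The function $Z_S$ is meromorphic on $\mathbf C$, and*
$$\mathrm{ord}_{s=\lambda}Z_S(s)=-\chi(\Gamma,\mathcal O_\lambda C^{-\sharp}(\Lambda)).$$

(iv) *For every $k\geq 1$ the module $\mathcal O_{(\lambda,k)}C^{-\sharp}(\Lambda)$ has finite-dimensional cohomology, and*
$$\chi(\Gamma,\mathcal O_{(\lambda,k)}C^{-\sharp}(\Lambda))=0,\qquad \chi_1(\Gamma,\mathcal O_{(\lambda,k)}C^{-\sharp}(\Lambda))=\sum_{p,j}(-1)^p\min(k,m_{p,j}).$$
*If $k\ge k(\lambda):=\max(0,\max m_{p,j})$, then the dimensions of these cohomology groups do not depend on $k$, and*
$$\mathrm{ord}_{s=\lambda}Z_S(s)=-\chi_1(\Gamma,\mathcal O_{(\lambda,k)}C^{-\sharp}(\Lambda)).$$

Thus the first two assertions of the conjecture hold exactly as Patterson stated them, and (1) holds whenever $k(\lambda)\le1$. The next theorem shows that (1) fails in general, and that no fixed $k$ can repair it.

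THEOREM 1.3. *Let $\sigma$ and $\varphi$ be trivial. For every $m\ge1$ there are a Schottky group $\Gamma\subset\mathrm{SO}(1,2)_0$ and $\lambda\in\mathbf C\setminus\mathbf R$ such that*
$$\mathrm{ord}_{s=\lambda}Z_S(s)=m,\qquad-\chi_1(\Gamma,\mathcal O_{(\lambda,k)}C^{-\sharp}(\Lambda))=\min(k,m)\quad\text{for all }k\geq 1 .$$

Rank one is not essential for Theorem 1.2. We prove it for any hyperbolic group acting on a manifold with expansion along an embedded copy of its boundary (Theorem 2.2). This includes all Anosov subgroups of semisimple Lie groups. We do not treat rank-one groups with parabolic elements, and we do not decide whether $k(\lambda)\le 1$ for generic $\Gamma$.

### 1.4. *The homotopy.*

The proof uses no scattering theory. We compute cohomology with the Rips complex of $\Gamma$. For each $x\in\Lambda$ we push simplices a long way towards $x$, and we arrange this to depend smoothly on $x$. The resulting chain map $T$ is homotopic to the identity. On cochains it acts as a transfer operator with small essential spectral radius, so the cochain complex reduces to a finite-dimensional one. A Lefschetz formula then expresses $Z_S'/Z_S$ through traces of the homotopy.

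Several ingredients have predecessors.

- The map $T$ is a combinatorial substitute for the geodesic flow acting on the tangential de Rham complex studied by Juhl [15].
- Chain maps which raise a valuation are the basic tool of Bieri and Renz [1].
- Closed orbits were counted by traces of chain homotopies by Geoghegan and Nicas [11].
- Section 3 is a version of Ruelle's theory [22], with a regularization argument in the spirit of Liverani and Tsujii [18].
- Theorem 1.3 uses the degeneration of Schottky groups to graphs, studied by Weich [24] and by Li, Matheus, Pan and Tao [17].

The meromorphic continuation is a by-product, and it is not the new point. For such results see [10], [9], and, for Anosov subgroups, [8], [13].

## 2. Expanding actions and the Rips complex

### 2.1. *Basic notions.*

For hyperbolic groups we refer to [3, III.H and III.Γ]. We fix a word metric, and rays and lines are geodesics for it.

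*Definition* 2.1. An *expanding system* consists of

- an infinite hyperbolic group $\Gamma$ acting smoothly on a closed Riemannian manifold $W$ of dimension $n\geq 1$,
- an equivariant embedding of $\partial\Gamma$ onto a subset $\Lambda\subset W$, by which we identify the two,
- a $\Gamma$-equivariant complex vector bundle $V\to W$, with action $\pi$ on sections,
- functions $b_g\in C^\infty(W,\mathbf R)$, $g\in\Gamma$, with $b_{gg'}(x)=b_g(x)+b_{g'}(g^{-1}x)$.

We require constants $c,C>0$ such that, whenever $g$ lies on a ray from $1$ to $x\in\Lambda$,
$$\|(Dg)_{g^{-1}x}\|\le Ce^{-c|g|},\qquad b_g(x)\ge c|g|-C.\tag{2}$$
The system is *analytic* if $W$, $V$, the actions and the functions $b_g$ are real analytic.

With a larger $C$, the estimates (2) persist for $g$ at bounded distance from the ray. We write $V(s)$ for $V$ with the action $\pi^s(g):=e^{-sb_g}\pi(g)$, and we define the modules of subsection 1.2 accordingly.

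An element $\gamma$ of infinite order has exactly two fixed points $\gamma^\pm$ in $\Lambda$. Its positive powers stay near a ray to $\gamma^+$. Let $\|\gamma\|:=\lim|\gamma^\nu|/\nu$. By (2), the eigenvalues of $D\gamma$ at $\gamma^+$ have modulus at most $e^{-c\|\gamma\|}$, and
$$l_\gamma:=b_\gamma(\gamma^+)\ge c\|\gamma\|.$$
We define
$$w(\gamma):=\frac{\mathrm{tr}(\gamma:V_{\gamma^+}\to V_{\gamma^+})}{|\det(1-(D\gamma)^{-1}_{\gamma^+})|},\qquad Z(s):=\exp\Big(-\sum_{[\gamma]\in C\Gamma}\frac{w(\gamma)e^{-sl_\gamma}}{n_\Gamma(\gamma)}\Big).$$
The numbers $\|\gamma\|$ are bounded away from zero, and each class in $C\Gamma$ contains an element of length at most $\|\gamma\|+C$. Hence the series converges for $\mathrm{Re}(s)\gg0$, and only finitely many classes have $l_\gamma$ below a given bound.

THEOREM 2.2. *For every expanding system, assertions* (ii)–(iv) *of Theorem* 1.2 *hold for $\sharp=\infty$, with $Z$ in place of $Z_S$. For an analytic system all assertions of Theorem* 1.2 *hold.*

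*Theorem* 2.2 *implies Theorem* 1.2. Take $W=\partial X=K/M$, $V=V(0)$ and $b_g(kM):=-\log a(g^{-1}k)$, where $a(\cdot)$ is the Iwasawa projection for $G=KAN$. Then $\pi^s$ is the principal series action in the compact picture.

The orbit map $\Gamma\to X$ is a quasi-isometric embedding, and it identifies $\partial\Gamma$ with $\Lambda$. By the Morse lemma, an element $g$ on a ray from $1$ to $x=kM$ has the form $g=kau$, with $u$ in a fixed compact set and $\log a\ge c|g|-C$. Now $b_g(x)=\log a+O(1)$, and $a$ contracts $T_{eP}\partial X\cong\bar{\mathbf n}$ exponentially. This gives (2).

Finally, $\gamma$ has trace $e^{\rho l_\gamma}\mathrm{tr}\,\sigma(m_\gamma)\,\mathrm{tr}\,\varphi(\gamma)$ on $V_{\gamma^+}$, and $|\det(D\gamma)_{\gamma^+}|=e^{-2\rho l_\gamma}$. Hence $Z=Z_S$. □

*Anosov subgroups.* Let $\Gamma$ be an infinite $P$-Anosov subgroup of a semisimple Lie group $G$ of any rank, and let $W=G/P$. The existence of the boundary embedding and the first inequality in (2) are part of the definition of the Anosov property in [16, §1]. The cocycle $b_g:=\log|\det D(g^{-1})|$ then satisfies the second inequality. So Theorem 2.2 applies to every homogeneous bundle twisted by any $\varphi$. One may also use any other Iwasawa cocycle which satisfies (2).

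The Lie group plays no further role until subsection 5.2.

### 2.2. *Kernels.*

Choose a contractible Rips complex with vertex set $\Gamma$, and let $\Sigma$ be its set of simplices, each with a chosen orientation. Its complex $(F,\partial)$ of oriented chains is a finite resolution of $\mathbf C$ by finitely generated projective $\mathbf C\Gamma$-modules. We write $|\alpha|$ for the dimension of $\alpha\in\Sigma$.

The distance between two simplices is the Hausdorff distance of their vertex sets. The distance from a simplex to a union of rays or lines is that of its nearest vertex. A ray from $\alpha$ is a ray from one of its vertices.

We use two consequences of the $\delta$-slimness of triangles with an ideal vertex. First, two rays $y,y'$ with the same endpoint satisfy a bound on $\mathrm{dist}(y(t),y'(t))$ which depends only on $\mathrm{dist}(y(0),y'(0))$. Second, if $y$ is a ray to $x$ and $L$ is a ray or line ending at $x$, then
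$$\mathrm{dist}(y(t),L)\le\max(\mathrm{dist}(y(0),L)-t,0)+2\delta.\tag{3}$$

Let $b_\alpha$ be the mean of the functions $b_v$ over the vertices $v$ of $\alpha$. Then
$$b_{g\alpha}(x)=b_g(x)+b_\alpha(g^{-1}x),\qquad|b_\beta-b_\alpha|\le C\,\mathrm{dist}(\alpha,\beta).\tag{4}$$

Let $\mathcal A$ be the algebra of germs along $\Lambda$ of smooth functions on $W$. The support of a germ is the set of points of $\Lambda$ near which it does not vanish identically. A *kernel* is an $\mathcal A$-linear $\Gamma$-equivariant endomorphism $K$ of $\mathcal A\otimes F$. We write
$$K\alpha=\sum_\beta K(\beta,\alpha)\beta .$$
Since $\Gamma\backslash\Sigma$ is finite, a kernel moves simplices by a bounded distance. Examples are $\partial$ and the kernel $[\partial,b]$ with entries $(b_\alpha-b_\beta)\partial(\beta,\alpha)$.

PROPOSITION 2.3. *There are kernels $T$ and $h$, of degrees $0$ and $1$, with*
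$$\partial h+h\partial=1-T,$$
*and a constant $C_0$, such that the following hold for $x\in\mathrm{supp}\,T(\beta,\alpha)$.*

(i) $b_\beta(x)-b_\alpha(x)\ge2$.

(ii) *If $1$ is a vertex of $\alpha$ and $g$ is a vertex of $\beta$, then $\|(Dg)_{g^{-1}x}\|\le\frac14$.*

(iii) *If $L$ is a ray or line ending at $x$, then $\mathrm{dist}(\beta,L)\le\max(\mathrm{dist}(\alpha,L),C_0)$.*

*Proof.* Fix an integer $R>0$. We construct a chain map $T$ which lifts the identity of $\mathcal A$ and satisfies
$$x\in\mathrm{supp}\,T(\beta,\alpha)\ \Longrightarrow\ \mathrm{dist}(\beta,y(R))\le r\ \text{ for every ray $y$ from $\alpha$ to $x$},\tag{5}$$
with $r$ independent of $R$. For fixed $\alpha$ and $x$, the points $y(R)$ have mutual distance at most some $r_0$ which is independent of $R$, $\alpha$ and $x$.

Augment the complex by $\mathcal A$ in degree $-1$, and let $T$ be the identity there. Suppose that $T$ has been constructed in degrees below $p$, with constant $r_{p-1}$. Let $|\alpha|=p$, let $x\in\Lambda$, and let $y$ be a ray from $\alpha$ to $x$.

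On a neighbourhood $U_x\subset W$ of $x$, the cycle $T\partial\alpha$ is a smooth function with values in the space of cycles supported in the ball of radius $r_{p-1}+r_0$ about $y(R)$. This space is finite-dimensional. By contractibility there is a linear map which fills its elements inside a concentric ball of some radius $r'$. By homogeneity $r'$ depends only on $r_{p-1}+r_0$. We obtain $f_x\in C^\infty(U_x)\otimes F_p$ with $\partial f_x=T\partial\alpha$.

By the Arzelà–Ascoli theorem we can shrink $U_x$ so that every ray from $\alpha$ to a point of $U_x\cap\Lambda$ agrees on $[0,R]$ with a ray to $x$. Then $f_x$ satisfies (5) on $U_x\cap\Lambda$ with $r_p:=r'+r_0$. Patch finitely many $f_x$ by a partition of unity, and average over the finite stabilizer of $\alpha$, taking orientations into account. Both operations preserve the boundary and (5). Do this for one simplex in each orbit, and extend equivariantly. The induction ends because the Rips complex is finite-dimensional.

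For $R$ large, (i) and (ii) follow from (2), (4) and (5). Assertion (iii) follows from (3) and (5) if $R\ge C_0:=r+2\delta$. Finally, $\mathcal A\otimes F$ is a projective resolution of $\mathcal A$ over the crossed product $\mathcal A\rtimes\Gamma$. So $T$ is homotopic to the identity by a kernel $h$. □

### 2.3. *A Lefschetz formula.*

For a kernel $K$ of degree zero and $[\gamma]\in C\Gamma$ put
$$\mathrm{Str}_\gamma K:=\sum_{\alpha\in\langle\gamma\rangle\backslash\Sigma}(-1)^{|\alpha|}K(\gamma\alpha,\alpha)(\gamma^+).$$
If $v$ is a vertex of a simplex which contributes, then $v^{-1}\gamma v$ lies in a finite set depending only on $K$. Hence the sum is finite, and it vanishes for all but finitely many classes.

Let $K_\nu:=T^\nu h[\partial,b]$. By Proposition 2.3 (i) we have $\mathrm{Str}_\gamma K_\nu=0$ for $\nu>l_\gamma+C$.

PROPOSITION 2.4. *If $l_\gamma$ is sufficiently large, then*
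$$\sum_{\nu\ge0}\mathrm{Str}_\gamma K_\nu=-l_\gamma.$$

*Proof.* Write $l=l_\gamma$, and evaluate all kernels and all $b_\alpha$ at $\gamma^+$. The resulting matrices commute with $\gamma$, and $b_{\gamma\alpha}=b_\alpha+l$. The constants below do not depend on $\gamma$.

Put $\kappa:=\sum_\nu T^\nu h$. By Proposition 2.3 (i), the infinite chain $\kappa\alpha$ has only finitely many terms below any given level of $b$. Moreover, $\partial\kappa+\kappa\partial=1$.

Let $\varrho(\alpha)$ be the distance from $\alpha$ to the union of the lines from $\gamma^-$ to $\gamma^+$. This function is $\gamma$-invariant, and its sublevel sets consist of finitely many $\langle\gamma\rangle$-orbits. By Proposition 2.3 (iii), the chain $\kappa\alpha$ stays uniformly close to every ray from $\alpha$ to $\gamma^+$. So (3) gives
$$\kappa(\beta,\alpha)\ne0\ \Longrightarrow\ \varrho(\beta)\le\max(\varrho(\alpha)-\mathrm{dist}(\alpha,\beta),0)+C_1.\tag{6}$$

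For $t\in\mathbf R$ let $\theta=\theta_t$ be the indicator function of $\{\alpha\mid b_\alpha<t\}$, viewed as a diagonal matrix. Then $\theta\kappa$ maps $F$ into $F$, and
$$\Phi:=(1-\partial\theta\kappa-\theta\kappa\partial)\gamma^{-1}=(1-\theta)\gamma^{-1}-[\partial,\theta]\kappa\gamma^{-1}$$
is a chain map which induces the identity on $H_*(F)=\mathbf C$. We claim that its diagonal has finite support and that
$$\sum_\beta(-1)^{|\beta|}\Phi(\beta,\beta)=1.\tag{7}$$

Draw an arrow $\alpha\to\beta$ if $\Phi(\beta,\alpha)\neq0$. After enlarging $C_1$, there are two possibilities for such an arrow:

(a) $\beta=\gamma^{-1}\alpha$ and $b_\beta\ge t$;

(b) $\beta$ lies in the layer $\mathcal L:=\{|b-t|\le C_1\}$, and $\varrho(\beta)\le\max(\varrho(\alpha)-\mathrm{dist}(\gamma^{-1}\alpha,\beta),0)+C_1$.

Arrows of type (a) lower $b$ by $l$, so every infinite path reaches $\mathcal L$. Let $\alpha\in\mathcal L$ and let $l$ be large. Then (a) is impossible. In case (b) we have $b_\beta-b_{\gamma^{-1}\alpha}\ge l-2C_1$, so $\mathrm{dist}(\gamma^{-1}\alpha,\beta)\ge C_1+1$ by (4). Therefore $\varrho(\beta)\le\max(\varrho(\alpha)-1,C_1)$.

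Hence every infinite path ends up in the finite set $B:=\mathcal L\cap\{\varrho\le C_1\}$, and no arrow leaves $B$. In particular, the diagonal of $\Phi$ is supported in $B$. By König's lemma every chain is mapped into the span of $B$ by some power of $\Phi$.

It follows that $F=F'\oplus F''$, where $F'=\bigcup_k\ker\Phi^k$, and $F''\subset\mathrm{span}(B)$ is the largest finite-dimensional subspace which $\Phi$ maps onto itself. Both summands are subcomplexes. Since $\Phi$ is the identity on homology, $F'$ is acyclic. The left side of (7) is the supertrace of $\Phi$ on $F''$, and this equals $1$ by the Hopf trace formula. This proves the claim.

Now put
$$J(\beta,\alpha):=(-1)^{|\alpha|}\kappa(\gamma\alpha,\beta)\,\partial(\beta,\alpha).$$
This function is $\gamma$-invariant. If $J(\beta,\alpha)\ne0$, then $\beta$ is a face of $\alpha$, and $\mathrm{dist}(\beta,\gamma\alpha)$ is large by (4). So (6) forces $\varrho(\alpha)\le C_1$. Thus $J$ is supported on finitely many $\langle\gamma\rangle$-orbits of pairs.

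The matrix $(1-\theta)\gamma^{-1}$ has zero diagonal, so (7) reads
$$\sum_{\beta,\alpha}J(\beta,\alpha)\big(\theta_t(\alpha)-\theta_t(\beta)\big)=1.$$
Integrate over $t\in[0,l]$ and unfold, using $\theta_t(\gamma\alpha)=\theta_{t-l}(\alpha)$ and $\int_{\mathbf R}(\theta_t(\alpha)-\theta_t(\beta))\,dt=b_\beta-b_\alpha$. We obtain
$$\sum_{(\beta,\alpha)\bmod\langle\gamma\rangle}J(\beta,\alpha)(b_\beta-b_\alpha)=l.$$
The left side is $-\sum_\nu\mathrm{Str}_\gamma K_\nu$. □

## 3. Contracting operators

### 3.1. *The spectrum.*

In this section $W$ is any closed Riemannian $n$-manifold, $\Lambda\subset W$ is compact and nonempty, and $E\to W$ is a vector bundle. We write $H^r$ for the Sobolev spaces of sections of $E$.

A *family of finite type* is a finite sum
$$(A_su)(x)=\sum_ja_j(s,x)\,u(\psi_j^{-1}x).$$
Here $\psi_j$ is a diffeomorphism between open subsets of $W$. The coefficient $a_j(s,x)\in\mathrm{Hom}(E_{\psi_j^{-1}x},E_x)$ is smooth, entire in $s$, and supported in a fixed compact subset of the range of $\psi_j$. The family is *contracting* if, for all $x=\psi_j(y)$ in that compact set,
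$$\|(D\psi_j)_y\|\le\tfrac12,\qquad\mathrm{dist}(x,\Lambda)\le\tfrac12\,\mathrm{dist}(y,\Lambda).$$

Let $T_s$ be a contracting family. For every distribution $u$,
$$\mathrm{supp}(T_s^\nu u)\subset\{x\mid\mathrm{dist}(x,\Lambda)\le C2^{-\nu}\}.\tag{8}$$

LEMMA 3.1. *For a bounded set $S\subset\mathbf C$ there is a constant $C$ with the following property. For all $r\in\mathbf N$ and $s\in S$, the essential spectral radius of $T_s$ on $H^{-r}$ is at most $C2^{-r}$, and the spectral radius is at most $\max(C2^{-r},\|T_s\|_{L^2})$.*

*Proof.* The transpose has the form $T_s'f=\sum_j\tilde a_j\cdot f\circ\psi_j$. The terms of $\nabla^rT_s'f$ which contain $\nabla^rf$ are $\tilde a_j\,(D\psi_j^*)^{\otimes r}(\nabla^rf)\circ\psi_j$. With the norms $\|f\|_r^2=\|\nabla^rf\|^2_{L^2}+\|f\|^2_{L^2}$ this gives
$$\|T_s'f\|_r\le C2^{-r}\|f\|_r+C_r\|f\|_{r-1},$$
where $C$ does not depend on $r$. Rellich's lemma gives the first assertion.

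A spectral point of modulus greater than $C2^{-r}$ is therefore an isolated eigenvalue. If its modulus also exceeded $\|T_s\|_{L^2}$, its Riesz projection would vanish on the dense subspace $L^2$. This is impossible. □

Fix $\lambda\in\mathbf C$. Choose $\varepsilon\in(0,1)$ which is not the modulus of an isolated eigenvalue of $T_\lambda$ on any $H^{-r}$, $r\in\mathbf N$. This excludes only countably many values. For large $r$ and for $s$ near $\lambda$ put
$$\Pi_s:=1-\frac1{2\pi i}\oint_{|\zeta|=\varepsilon}(\zeta-T_s)^{-1}d\zeta .$$
This is a holomorphic family of projections of finite rank on $H^{-r}$. The neighbourhood of $\lambda$ may depend on $r$.

LEMMA 3.2. (i) *The range of $\Pi_s$ does not depend on $r$, and it consists of distributions supported on $\Lambda$. Near $\lambda$ the maps $\Pi_s:H^{-r-n-1}\to H^{-r}$ are uniformly bounded.*

(ii) *On $H^{-r}$ we have $\|T_s^\nu(1-\Pi_s)\|\le C_r\varepsilon^\nu$ and $\|T_s^\nu\|\le C_rC^\nu$, where $C$ is independent of $r$ and $\varepsilon$.*

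(iii) *Every closed $T_s$-invariant subspace of $H^{-r}$ is preserved by $\Pi_s$.*

(iv) *If $\|T_s\|_{L^2}<1$ for $\mathrm{Re}(s)\gg0$, then $1-T_s$ is invertible on $H^{-r}$ for all $s\ne\lambda$ near $\lambda$.*

*Proof.* For $r<r'$ the two projections agree on the dense subspace $H^{-r}\subset H^{-r'}$. Since they have finite rank, their ranges coincide. A holomorphic frame of the range in $H^{-r}$ is also one in $H^{-r'}$, which gives the uniform bound. The operator $T_s$ is bijective on the range, so (8) gives the support property.

Assertion (ii) follows from Cauchy's formula and Lemma 3.1. Assertion (iii) holds because the contour lies in the unbounded component of the resolvent set.

For (iv), take a disc containing $\lambda$ and a point where $\|T_s\|_{L^2}<1$. By Lemma 3.1 the analytic Fredholm theorem applies on this disc if $r$ is large enough. Invertibility of $1-T_s$ can be tested on the range of $\Pi_s$, so it does not depend on $r$. □

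### 3.2. *Flat traces.*

Let $A_s$ be a family of finite type. Expand $A_sT_s^\nu$ into at most $C^{\nu+1}$ terms $a\cdot u\circ\psi^{-1}$. In each term $\|D\psi\|\le C2^{-\nu}$ on the support. For $\nu$ at least a suitable $\nu_0$ we define
$$\mathrm{tr}^\flat(A_sT_s^\nu):=\sum_{\text{terms}}\ \sum_{\substack{\psi(x)=x\\ a(x)\neq0}}\frac{\mathrm{tr}\,a(x)}{|\det(1-(D\psi)_x^{-1})|}.$$

LEMMA 3.3. *If $\varepsilon$ is sufficiently small and $r$ is large, then, uniformly for $s$ near $\lambda$,*
$$|\mathrm{tr}^\flat(A_sT_s^\nu)-\mathrm{tr}(A_sT_s^\nu\Pi_s)|\le C_r2^{-\nu},\qquad\nu\geq\nu_0 .$$

*Proof.* Cover $W$ by finitely many charts which trivialize $E$, and regard them as subsets of $\mathbf T^n=\mathbf R^n/\mathbf Z^n$. Choose subordinate smooth functions $\chi_i$ with $\sum\chi_i^2=1$. The maps $\iota u:=(\chi_iu)_i$ and $\jmath v:=\sum\chi_iv_i$ go between sections of $E$ and vector-valued functions on $\mathbf T^n$, and $\jmath\iota=1$.

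Let $e_\xi$ run through the products of the exponentials $e^{2\pi i\xi\cdot x}$, $\xi\in\mathbf Z^n$, with the standard basis vectors. With the $L^2$-pairing put
$$t_\nu(\xi):=\langle\iota A_sT_s^\nu\jmath e_\xi,e_\xi\rangle,\qquad p_\nu(\xi):=\langle\iota A_sT_s^\nu\Pi_s\jmath e_\xi,e_\xi\rangle .$$
The $e_\xi$ are orthogonal in every Sobolev space, so $\sum_\xi p_\nu(\xi)=\mathrm{tr}(A_sT_s^\nu\Pi_s)$.

After the substitution $x=\psi(y)$, the contribution of one term to $t_\nu(\xi)$ is
$$\int f(y)\,e^{2\pi i\xi\cdot(y-\psi(y))}\,dy .$$
Here $f$ is the product of $\chi_i(y)\chi_i(\psi(y))\,|\det D\psi(y)|$ with a diagonal entry of $a(\psi(y))$. If $\nu_0$ is large, then $\|D\psi\|\le\frac12$ on $\mathrm{supp}f$ in these coordinates. The derivatives of $f$ and $\psi$ up to order $n+2$ are $O(C^\nu)$ there. Integrating by parts $n+1$ times gives
$$|t_\nu(\xi)|\le C^\nu\langle\xi\rangle^{-n-1},$$
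with $C$ independent of $r$ and $\varepsilon$. The integral is a Fourier coefficient of the push-forward of $f\,dy$ under the local diffeomorphism $y\mapsto y-\psi(y)$. Fourier inversion at $0$ therefore gives $\sum_\xi t_\nu(\xi)=\mathrm{tr}^\flat(A_sT_s^\nu)$.

We have $\|e_\xi\|_{H^{r}}\asymp\langle\xi\rangle^r$. Hence Lemma 3.2 (i), (ii) gives
$$|p_\nu(\xi)|\le C_rC^\nu\langle\xi\rangle^{-n-1},\qquad|t_\nu(\xi)-p_\nu(\xi)|\le C_r\varepsilon^\nu .$$
We now have two bounds for $|t_\nu-p_\nu|$. Their weighted geometric mean is
$$|t_\nu(\xi)-p_\nu(\xi)|\le C_r\big(C\varepsilon^{1/(2n+2)}\big)^\nu\langle\xi\rangle^{-n-1/2}.$$
Choose $\varepsilon$ with $C\varepsilon^{1/(2n+2)}\le\frac12$ and sum over $\xi$. □

PROPOSITION 3.4. *Suppose that $\|T_s\|_{L^2}<1$ for $\mathrm{Re}(s)\gg0$. Then $\sum_{\nu\ge\nu_0}\mathrm{tr}^\flat(A_sT_s^\nu)$ converges there and extends meromorphically to $\mathbf C$. Near $\lambda$ it differs from $\mathrm{tr}(A_s(1-T_s)^{-1}\Pi_s)$ by a holomorphic function.*

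*Proof.* Consider the power series $\sum_{\nu\geq\nu_0}\zeta^\nu\,\mathrm{tr}^\flat(A_sT_s^\nu)$. By Lemma 3.3, for $s$ near $\lambda$ it is the sum of a holomorphic function on $|\zeta|<2$ and of
$$\mathrm{tr}\big(A_s(\zeta T_s)^{\nu_0}(1-\zeta T_s)^{-1}\Pi_s\big).$$
The expressions obtained for different $\lambda$ agree for small $\zeta$, and hence on their common domain. By Lemma 3.2 (iv) we may set $\zeta=1$ and obtain a meromorphic function of $s$. For $\mathrm{Re}(s)\gg0$ the spectral radius of $T_s\Pi_s$ is less than one by Lemma 3.1, so the series converges to this function. □

## 4. Cohomology

### 4.1. *Reduction to a finite-dimensional complex.*

We return to an expanding system. Choose representatives $\alpha_i$, $i\in I$, of $\Gamma\backslash\Sigma$, each having $1$ as a vertex. Let $\Gamma_i$ be their stabilizers.

For a module $\mathcal M$ over $\mathcal A\rtimes\Gamma$, the complex $C^*(\mathcal M):=\mathrm{Hom}_\Gamma(F,\mathcal M)$ computes $H^*(\Gamma,\mathcal M)$. Kernels act on it by precomposition. We embed $C^*(\mathcal M)$ into $\mathcal M^I$ by $u\mapsto(u(\alpha_i))_i$. The action of a kernel $K$ is then the restriction of
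$$(\hat Ku)_i:=\sum_{j\in I}\frac1{|\Gamma_j|}\sum_{g\in\Gamma}K(g\alpha_j,\alpha_i)\,g\,u_j .\tag{9}$$
The operator $\hat1$ is a projection onto $C^*(\mathcal M)$. Taking the regular module shows that $\widehat{KK'}=\hat K'\hat K$ as matrices over $\mathcal A\rtimes\Gamma$.

By (4), multiplication of $u(\alpha)$ by $e^{sb_\alpha}$ identifies the cochains with values in $C^{-\infty}(\Lambda,V(s))$ with those for $s=0$. Under this identification $K$ acts as the kernel with entries $e^{-s(b_\beta-b_\alpha)}K(\beta,\alpha)$. Let $K_s$ be the corresponding operator (9), with $g$ acting by $\pi(g)$. We write $d_s$ for $\partial_s$. On cochains we have
$$d_sh_s+h_sd_s=1-T_s,\qquad\dot d_s=[\partial,b]_s,$$
where the dot is the derivative in $s$.

Choosing smooth representatives of the finitely many germs in (9) makes $K_s$ a family of finite type on $E:=V^{I}$. The choice does not affect its action on distributions supported on $\Lambda$.

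For $T$ we choose representatives supported in very small neighbourhoods of the supports of the germs. By Proposition 2.3 (ii), each $g$ which occurs has $\|Dg\|\le\frac12$ on a neighbourhood of the compact set $g^{-1}\mathrm{supp}\,T(g\alpha_j,\alpha_i)\subset\Lambda$. Join a point $y$ close to this set to its nearest point in $\Lambda$. Since $g\Lambda=\Lambda$, we get $\mathrm{dist}(gy,\Lambda)\le\frac12\mathrm{dist}(y,\Lambda)$. Thus $T_s$ is contracting.

By Proposition 2.3 (i) we may also assume that $b_{g\alpha_j}-b_{\alpha_i}\ge1$ on the supports. Then $\|T_s\|_{L^2}<1$ for $\mathrm{Re}(s)\gg0$, and all of Section 3 applies.

Let $\mathcal C_r\subset H^{-r}$ be the closed subspace of cochains supported on $\Lambda$. It is preserved by $d_s$, $h_s$ and $T_s$. It contains the range of $\Pi_s$, because this range is supported on $\Lambda$ and is mapped onto itself by $T_s$. On $\mathcal C_r$ the operator $d_s$ commutes with $T_s$, and hence with $\Pi_s$.

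The germs at $\lambda$ of holomorphic sections of $\mathrm{im}\,\Pi_s$ therefore form a finite complex $\mathcal E$ of free $\mathcal O$-modules of finite rank, where now $z=s-\lambda$. It does not depend on $r$.

PROPOSITION 4.1. *We have $H^*(\Gamma,\mathcal O_\lambda C^{-\infty}(\Lambda))\cong H^*(\mathcal E)$. The complex $\mathcal E$ is a direct sum of complexes $\mathcal O\xrightarrow{z^m}\mathcal O$ with $m\ge0$, each placed in two consecutive degrees.*

*Proof.* On $\mathcal C_r$ the holomorphic family
$$h_s\,\big(1-T_s(1-\Pi_s)\big)^{-1}(1-\Pi_s)$$
is a homotopy between $1$ and $\Pi_s$. So $\mathcal E$ is quasi-isomorphic to the complex of germs of holomorphic maps to $\mathcal C_r$. By the Banach–Steinhaus theorem, a germ of a holomorphic family of distributions is holomorphic with values in some $H^{-r}$. Passing to the direct limit over $r$ proves the first assertion.

For $s\ne\lambda$ near $\lambda$, the operator $\kappa_s:=h_s(1-T_s)^{-1}$ satisfies
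$$d_s\kappa_s+\kappa_sd_s=1 .$$
Hence $\Pi_s\kappa_s\Pi_s$ contracts $\mathrm{im}\,\Pi_s$, and $H^*(\mathcal E)$ is a torsion module. The second assertion is now the elementary divisor theorem over the principal ideal domain $\mathcal O$. □

This proves assertion (ii) for $\sharp=\infty$. The numbers $m_{p,j}$ are the positive exponents of the summands placed in degrees $p-1$ and $p$.

### 4.2. *Hyperfunctions.*

In this subsection the system is analytic. Put $V^\dagger:=V^*\otimes|\Lambda^nT^*W|$. The Fréchet space $C^{-\omega}(\Lambda,V)$ is the dual of the space of germs along $\Lambda$ of analytic sections of $V^\dagger$. By [6, Lemma 4.1], holomorphic maps to this space are the same as holomorphic families of hyperfunctions supported on $\Lambda$.

The map $T$ cannot act on hyperfunctions, because its coefficients are only smooth. We let it act on a Dolbeault complex instead.

Let $W_c$ be a Stein complexification of $W$ to which $V^\dagger$ extends holomorphically, and put $\mathcal V:=(V^\dagger)^*\otimes\Lambda^{n,0}T^*W_c$. Let $\mathcal D^q(U)$ be the space of $\mathcal V$-valued $(0,q)$-forms with distribution coefficients on $U\subset W_c$. Consider the restriction map of $\bar\partial$-complexes
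$$\mathrm{res}:\mathcal O_\lambda\mathcal D^*(W_c)\to\mathcal O_\lambda\mathcal D^*(W_c\setminus\Lambda),$$
where $\mathcal O_\lambda$ again denotes germs of holomorphic families.

Let $\mathcal N$ be its kernel and $\mathcal Q$ its cokernel. Let $\mathcal R$ be its mapping cone, graded by
$$\mathcal R^q=\mathcal O_\lambda\mathcal D^q(W_c)\oplus\mathcal O_\lambda\mathcal D^{q-1}(W_c\setminus\Lambda).$$
There is a long exact sequence
$$\dots\to H^q(\mathcal N)\to H^q(\mathcal R)\to H^{q-1}(\mathcal Q)\to H^{q+1}(\mathcal N)\to\dots\tag{10}$$
Neither $\mathcal N$, $\mathcal Q$ nor (10) changes if $W_c$ is replaced by a smaller neighbourhood of $\Lambda$. Each $\pi^s(g)$ extends holomorphically to a neighbourhood of $W$. So $\Gamma$ acts on all of these objects.

LEMMA 4.2. *We have $H^q(\mathcal Q)=0$ for $q\ne n-1$, and*
$$H^{n-1}(\mathcal Q)\cong\mathcal O_\lambda C^{-\omega}(\Lambda)/\mathcal O_\lambda C^{-\infty}(\Lambda)$$
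*as $\Gamma$-modules.*

*Proof.* We first compute $H^*(\mathcal R)$. The compact set $\Lambda\subset W$ has a basis of Stein neighbourhoods [12]. By the Martineau–Harvey duality theorem (see [23]), the local cohomology $H^q_\Lambda(W_c,\mathcal V)$ vanishes for $q\ne n$ and equals $C^{-\omega}(\Lambda,V)$ for $q=n$.

This local cohomology is computed by the analogue of $\mathcal R$ with smooth forms and without parameter, which is a complex of Fréchet spaces. The duality is induced by a continuous map on its cocycles $(u,v)$ of degree $n$. Namely, one integrates a holomorphic germ against $\chi u\pm\bar\partial\chi\wedge v$, where $\chi$ is a cut-off function equal to one near $\Lambda$.

For a disc $S$ the space $\mathcal O(S)$ is nuclear, so the functor $\mathcal O(S,\cdot)$ preserves short exact sequences of Fréchet spaces. We may therefore add the parameter. We may then replace smooth forms by distributional ones. Indeed, by the Dolbeault lemma with a holomorphic parameter, both give fine resolutions of the sheaf $U\mapsto\mathcal O(S\times U,\mathcal V)$ on $W_c$. Letting $S$ shrink to $\lambda$, we find that $H^*(\mathcal R)$ is $\mathcal O_\lambda C^{-\omega}(\Lambda)$, placed in degree $n$.

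Next we compute $H^*(\mathcal N)$. This is the complex of sections of a complex of fine sheaves on $\Lambda$. Choose holomorphic coordinates $x+iy$ with $W=\{y=0\}$, and a holomorphic frame. A germ of a family of distributions supported on $\Lambda$ is uniquely a finite sum $\sum_\mu u_\mu(s,x)\,\partial_y^\mu\delta(y)$, where the $u_\mu$ are families of distributions on $W$ supported on $\Lambda$.

Let $\mathcal M$ be the stalk of the sheaf of such $u_\mu$, and write $\eta_j$ for $\partial_{y_j}$. The stalk complex is the Koszul complex of the commuting operators $\partial_{x_j}+i\eta_j$ on $\mathcal M[\eta_1,\dots,\eta_n]$. Division with remainder in one variable after another shows that its cohomology is $\mathcal M$, placed in degree $n$. All the sheaves involved are fine. So $H^*(\mathcal N)$ is $\mathcal O_\lambda C^{-\infty}(\Lambda)$, placed in degree $n$.

Under these identifications $H^n(\mathcal N)\to H^n(\mathcal R)$ is, up to sign, the inclusion of distributions into hyperfunctions. Since this map is injective, (10) proves the lemma. □

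LEMMA 4.3. *For every $q$ we have $H^*(\Gamma,\mathcal Q^q)=0$.*

*Proof.* The algebra $\mathcal A_c$ of germs along $\Lambda$ of smooth functions on $W_c$ acts on $\mathcal Q^q$. The construction of $T$ and $h$ uses only germs along $\Lambda$, so it can be carried out over $\mathcal A_c$. Proposition 2.3 (ii) remains true, because at points of $W$ the differential of the extension of $g$ is the complexification of $Dg$.

Replace $W_c$ by the double of a closed tubular neighbourhood of $W$. This does not change $\mathcal Q^q$. As in subsection 4.1, formula (9), with $g$ acting by $\pi^s(g)$, defines a contracting family $T_s$ on this closed manifold.

The operator $1-T$ is null-homotopic on $C^*(\mathcal Q^q)$, and this complex is a $T$-invariant direct summand of $(\mathcal Q^q)^I$ with $T$-invariant complement. It therefore suffices to show that $1-T$ is bijective on $(\mathcal Q^q)^I$.

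The family $T_s$ acts on distributions on the complement of $\Lambda$. By (8), the series $\sum_\nu T_s^\nu$ is locally finite there. So $1-T_s$ is bijective on holomorphic families of such distributions. This gives surjectivity on the quotient.

For injectivity, suppose that $(1-T_s)u_s=\mathrm{res}(f_s)$, where $f_s$ is a holomorphic family of distributions on the closed manifold. Near $\lambda$ the family $f_s$ is holomorphic in some $H^{-r}$. Put
$$v_s:=\big(1-T_s(1-\Pi_s)\big)^{-1}f_s .$$
Then $(1-T_s)v_s=f_s-T_s\Pi_sv_s$, and the last term is supported on $\Lambda$ by Lemma 3.2 (i). Hence $(1-T_s)(u_s-\mathrm{res}\,v_s)=0$, and so $u_s=\mathrm{res}\,v_s$. Thus $u$ represents zero. □

Now consider the finite double complex $C^*(\mathcal Q^*)$. By Lemma 4.3 its total cohomology vanishes. The functors $C^p$ are exact, so Lemma 4.2 gives
$$H^*\big(\Gamma,\mathcal O_\lambda C^{-\omega}(\Lambda)/\mathcal O_\lambda C^{-\infty}(\Lambda)\big)=0.$$
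This proves the first isomorphism in assertion (i).

### 4.3. *Finite Taylor series.*

Consider the exact sequence
$$0\to\mathcal O_\lambda C^{-\sharp}(\Lambda)\xrightarrow{z^k}\mathcal O_\lambda C^{-\sharp}(\Lambda)\to\mathcal O_{(\lambda,k)}C^{-\sharp}(\Lambda)\to0 .$$
Its long exact sequence and the five lemma give the second isomorphism in assertion (i).

The kernel and the cokernel of $z^k$ on $H^p(\Gamma,\mathcal O_\lambda C^{-\sharp}(\Lambda))$ both have dimension $c_p(k):=\sum_j\min(k,m_{p,j})$. Therefore
$$\dim H^p(\Gamma,\mathcal O_{(\lambda,k)}C^{-\sharp}(\Lambda))=c_p(k)+c_{p+1}(k).\tag{11}$$
Since $c_0(k)=0$, it follows that $\chi=0$ and $\chi_1=\sum_p(-1)^pc_p(k)$. Thus assertion (iv) follows from assertion (iii), which we prove next.

## 5. The divisor of the zeta function

### 5.1. *Singularities and cohomology.*

We apply Proposition 3.4 to $A_s:=(-1)^{\deg}\,\dot d_sh_s$.

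LEMMA 5.1. *For $\mathrm{Re}(s)\gg0$,*
$$\sum_{\nu\ge\nu_0}\mathrm{tr}^\flat(A_sT_s^\nu)=-\frac{Z'(s)}{Z(s)}+e(s),$$
*where $e$ is an entire function.*

*Proof.* Along $\Lambda$ the coefficients of $\dot d_sh_sT_s^\nu$ are those of $(K_\nu)_s$. Let $x$ be a fixed point which contributes to the flat trace, and let $g\in\Gamma$ be the map in the corresponding term.

We have $\mathrm{dist}(x,\Lambda)\le C2^{-\nu}\mathrm{dist}(x,\Lambda)$, so $x\in\Lambda$ if $\nu_0$ is large. Moreover $\|(Dg)_x\|<1$. Hence $g$ has infinite order, and $x=g^+$, because $g^{-1}$ is contracting at $g^-$. Since $b_{g\alpha}(g^+)-b_\alpha(g^+)=l_g$, formula (9) gives
$$\mathrm{tr}^\flat(A_sT_s^\nu)=\sum_{g\text{ of infinite order}}w(g)e^{-sl_g}\sum_{i\in I}\frac{(-1)^{|\alpha_i|}}{|\Gamma_i|}K_\nu(g\alpha_i,\alpha_i)(g^+).$$

Write the elements of a class $[\gamma]$ as $g=v^{-1}\gamma v$ with $v\in\langle\gamma\rangle\backslash\Gamma$. Each element occurs $n_\Gamma(\gamma)$ times, and
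$$K_\nu(g\alpha_i,\alpha_i)(g^+)=K_\nu(\gamma v\alpha_i,v\alpha_i)(\gamma^+).$$
The group $\langle\gamma\rangle$ acts freely on $\Sigma$, so each element of $\langle\gamma\rangle\backslash\Gamma\alpha_i$ occurs $|\Gamma_i|$ times as $v\alpha_i$. Therefore
$$\mathrm{tr}^\flat(A_sT_s^\nu)=\sum_{[\gamma]\in C\Gamma}\frac{w(\gamma)e^{-sl_\gamma}}{n_\Gamma(\gamma)}\,\mathrm{Str}_\gamma K_\nu .$$

There are at most $C^{\nu+1}$ terms in the flat trace, each of size at most $C^{\nu+1} e^{-(\nu-C)\mathrm{Re}(s)}$. So for $\mathrm{Re}(s)\gg0$ we may sum over $\nu$ first. By Proposition 2.4, we have $\sum_{\nu\ge\nu_0}\mathrm{Str}_\gamma K_\nu=-l_\gamma$ for all but finitely many classes. The exceptional classes contribute a finite sum of exponentials. □

Write $\mathrm{str}$ for the supertrace. By Lemma 5.1 and Proposition 3.4, the function $Z'/Z$ extends meromorphically to $\mathbf C$. Near $\lambda$ it differs from $-\mathrm{str}(\dot d_s\kappa_s\Pi_s)$ by a holomorphic function. This operator has range in $\mathcal C_r$, so its trace may be computed there.

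LEMMA 5.2. *The principal part of $\mathrm{str}(\dot d_s\kappa_s\Pi_s)$ at $\lambda$ is $\sum_{p,j}(-1)^pm_{p,j}/z$.*

*Proof.* The family $\Pi_s\Pi_\lambda+(1-\Pi_s)(1-\Pi_\lambda)$ is invertible near $\lambda$ and conjugates $\Pi_\lambda$ to $\Pi_s$. Compose it with a holomorphic change of basis in $\mathrm{im}\,\Pi_\lambda$. We obtain a holomorphic family $U_s$ of degree-preserving automorphisms of $\mathcal C_r$ such that $U_s^{-1}\Pi_sU_s=\Pi_\lambda$, and such that $U_s^{-1}d_sU_s$ has the normal form of Proposition 4.1 on $\mathrm{im}\,\Pi_\lambda$.

Passing to this frame replaces $\dot d$ by $\dot d+dB-Bd$, where $B=\dot UU^{-1}$. The operator $\kappa\Pi$ has finite rank and degree $-1$, and $d\kappa\Pi+\kappa\Pi d=\Pi$. So the supertrace changes by
$$\mathrm{str}\big((dB-Bd)\kappa\Pi\big)=-\mathrm{str}(B\Pi),$$
which is holomorphic.

In the new frame $\dot d$ commutes with the constant projection $\Pi_\lambda$, and it is block diagonal on its range. Hence only the diagonal blocks of $\kappa$ contribute. They are contractions of the corresponding summands. On a summand $\mathcal O\xrightarrow{z^m}\mathcal O$ in degrees $p-1$ and $p$, the only contraction is $z^{-m}$. Its contribution is $(-1)^pm/z$. □

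Thus $Z'/Z$ has only simple poles, and its residue at $\lambda$ is the integer
$$-\sum_{p,j}(-1)^pm_{p,j}=-\chi(\Gamma,\mathcal O_\lambda C^{-\infty}(\Lambda)).$$
Hence $Z$ is meromorphic on $\mathbf C$ and has this order at $\lambda$. This proves assertion (iii), and completes the proof of Theorems 2.2 and 1.2. □

### 5.2. *Jordan blocks of arbitrary length.*

We now prove Theorem 1.3. Fix $m\ge1$ and put $\zeta_0:=1+i$. For $\ell=(\ell_1,\dots,\ell_g)\in(0,\infty)^g$ define
$$f(\zeta,\ell):=1-\sum_{i=1}^g\frac2{1+e^{\zeta\ell_i}}.$$
Let $j^m$ denote the vector in $\mathbf C^{m+1}$ of the $\zeta$-derivatives of orders $0,\dots,m$ at $\zeta_0$.

LEMMA 5.3. *There are $g\geq2$ and $\ell^0$ such that $f(\cdot,\ell^0)$ vanishes at $\zeta_0$ to order exactly $m$, and $\ell\mapsto j^mf(\cdot,\ell)$ is a submersion at $\ell^0$.*

*Proof.* Consider the curve
$$v(t):=j^m\frac{2}{1+e^{\zeta t}},\qquad t>0,$$
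in the real vector space $\mathbf C^{m+1}$. Its components satisfy $v_k(t)=2(-t)^ke^{-(1+i)t}(1+o(1))$ as $t\to\infty$. So every nonzero real linear form takes both signs on the curve. This has two consequences.

First, the vectors $v'(t)$ span. Choose $2m+2$ parameters at which they form a basis. The sums $\sum v(t_i)$, taken at nearby parameters where the $v'(t_i)$ still form a basis, cover a ball of some radius $\eta>0$. Sums of $N$ such expressions cover a ball of radius $N\eta$.

Second, the convex cone generated by the curve is the whole space, and so is the cone generated by finitely many of its points. Rounding coefficients to integers shows that every vector lies within a fixed distance $C$ of a finite sum of values of $v$.

Take $N\eta>C$. Then every vector is a finite sum $\sum v(\ell_i)$ for which the $v'(\ell_i)$ span. Apply this to $(1,0,\dots,0,1)$. □

Let $a$ run through an alphabet of $2g$ letters with a fixed point free involution $a\mapsto\bar a$. Attach the numbers $\ell_i$ to the $g$ pairs, so that $\ell_{\bar a}=\ell_a$. Choose real points $p_a$ at mutual distance at least $4$, and let $D_a\subset\mathbf C$ be the unit disc about $p_a$. For $t>0$ put
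$$\gamma_a(x):=p_a-\frac{e^{-t\ell_a}}{x-p_{\bar a}}.$$
Then $\gamma_a\in\mathrm{PSL}(2,\mathbf R)\cong\mathrm{SO}(1,2)_0$ and $\gamma_{\bar a}=\gamma_a^{-1}$. Each $\gamma_a$ maps the complement of $D_{\bar a}$ into a compact subset of $D_a$. So these elements generate a Schottky group $\Gamma$, which is free and convex cocompact.

Let $\mathcal H$ be the space of square integrable holomorphic functions on $\bigcup D_a$. Define
$$(L_s\phi)(x):=\sum_{a\ne\bar c}\gamma_a'(x)^s\,\phi(\gamma_ax),\qquad x\in D_c .$$
The operator $L_s$ is of trace class, and $\det(1-L_s)=Z_S(s-\frac12)$ (see [14], [2, Ch. 15]).

Put $s=\zeta/t$ and let $t\to\infty$. On $D_c$ we have $\gamma_a'(x)^s\to u_a:=e^{-\zeta\ell_a}$. Expanding $\phi$ in powers of $x-p_a$ shows that $\phi\mapsto\phi\circ\gamma_a$ converges in trace norm to $\phi\mapsto\phi(p_a)$. Hence $L_{\zeta/t}\to L'-L''$ in trace norm, uniformly for $(\zeta,\ell)$ near $(\zeta_0,\ell^0)$, where
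$$L'\phi:=\sum_au_a\phi(p_a),\qquad(L''\phi)_{|D_c}:=u_{\bar c}\,\phi(p_{\bar c}).$$
The operator $L'$ has rank one. We have $\det(1+L'')=\prod_i(1-e^{-2\zeta\ell_i})\ne0$, and $(1+L'')^{-1}1$ equals $(1+u_c)^{-1}$ on $D_c$. Consequently,
$$f_t(\zeta,\ell):=\frac{\det(1-L_{\zeta/t})}{\prod_i(1-e^{-2\zeta\ell_i})}\longrightarrow1-\sum_a\frac{u_a}{1+u_a}=f(\zeta,\ell).$$

By Cauchy's estimates, the continuous maps $\ell\mapsto j^mf_t(\cdot,\ell)$ converge uniformly near $\ell^0$ to the submersion of Lemma 5.3. By Brouwer's fixed point theorem, for every large $t$ there is $\ell$ near $\ell^0$ with $j^mf_t(\cdot,\ell)=j^mf(\cdot,\ell^0)$. For the corresponding group put
$$s_0:=\zeta_0/t,\qquad\lambda:=s_0-\tfrac12 .$$
Then $\lambda\notin\mathbf R$ and $\mathrm{ord}_{s=\lambda}Z_S(s)=m$.

For large $t$ the operator $1-L_{s_0}+L'$ is close to $1+L''$, and so it is invertible. Therefore $1-L_{s_0}$ has a cokernel of dimension at most one.

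Distribution sections of $V(\lambda)$ are functionals on $s_0$-densities. Let $u\in C^{-\infty}(\Lambda,V(\lambda))$ be $\Gamma$-invariant. Since $\gamma_a^{-1}(\Lambda\cap D_a)=\Lambda\setminus D_{\bar a}$, invariance gives $\langle u,\phi\rangle=\langle u,L_{s_0}\phi\rangle$ for all $\phi\in\mathcal H$. Polynomials are dense in the smooth functions on a compact interval, so $u$ is determined by its restriction to $\mathcal H$. It follows that
$$\dim H^0(\Gamma,C^{-\infty}(\Lambda,V(\lambda)))\le1.\tag{12}$$

Since $\Gamma$ is free, its cohomology vanishes in degrees $p\geq 2$. So only the numbers $m_{1,j}$ occur, and their sum is $m$ by Theorem 1.2 (iii). By (11) with $p=0$ and $k=1$, the number of them is the dimension in (12). Hence there is exactly one, and
$$H^1(\Gamma,\mathcal O_\lambda C^{-\sharp}(\Lambda))\cong\mathcal O/z^m\mathcal O .$$
Theorem 1.2 (iv) now gives $-\chi_1(\Gamma,\mathcal O_{(\lambda,k)}C^{-\sharp}(\Lambda))=\min(k,m)$. This proves Theorem 1.3. □

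## References

[1] R. Bieri and B. Renz, Valuations on free resolutions and higher geometric invariants of groups, *Comment. Math. Helv.* 63 (1988).

[2] D. Borthwick, *Spectral Theory of Infinite-Area Hyperbolic Surfaces*, 2nd ed., Birkhäuser, 2016.

[3] M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[4] U. Bunke and M. Olbrich, Γ-cohomology and the Selberg zeta function, *J. Reine Angew. Math.* 467 (1995), 199–219.

[5] U. Bunke and M. Olbrich, Cohomological properties of the canonical globalizations of Harish-Chandra modules, *Ann. Global Anal. Geom.* 15 (1997).

[6] U. Bunke and M. Olbrich, Group cohomology and the singularities of the Selberg zeta function associated to a Kleinian group, *Ann. of Math.* 149 (1999), 627–689.

[7] A. Deitmar, Selberg zeta functions for spaces of higher rank, arXiv:math/0209383.

[8] B. Delarue, D. Monclair and A. Sanders, Locally homogeneous Axiom A flows I, II, arXiv:2403.14257, arXiv:2502.20195.

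[9] S. Dyatlov and C. Guillarmou, Pollicott–Ruelle resonances for open systems, *Ann. Henri Poincaré* 17 (2016).

[10] D. Fried, The zeta functions of Ruelle and Selberg I, *Ann. Sci. École Norm. Sup.* 19 (1986).

[11] R. Geoghegan and A. Nicas, Trace and torsion in the theory of flows, *Topology* 33 (1994).

[12] H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, *Ann. of Math.* 68 (1958).

[13] Y. Guedes Bonthonneau, T. Lefeuvre and T. Weich, The spectrum of Anosov representations, arXiv:2603.24519.

[14] L. Guillopé, K. Lin and M. Zworski, The Selberg zeta function for convex co-compact Schottky groups, *Comm. Math. Phys.* 245 (2004).

[15] A. Juhl, *Cohomological Theory of Dynamical Zeta Functions*, Birkhäuser, 2001.

[16] M. Kapovich, B. Leeb and J. Porti, Anosov subgroups: dynamical and geometric characterizations, *Eur. J. Math.* 3 (2017), arXiv:1703.01647.

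[17] J. Li, C. Matheus, W. Pan and Z. Tao, Selberg, Ihara and Berkovich, arXiv:2412.20754.

[18] C. Liverani and M. Tsujii, Zeta functions and dynamical systems, *Nonlinearity* 19 (2006).

[19] M. Olbrich, Cohomology of convex cocompact groups and invariant distributions on limit sets, arXiv:math/0207301.

[20] S. J. Patterson, conference talk, Warwick, 1993; see [6, §1.3].

[21] S. J. Patterson and P. Perry, The divisor of Selberg's zeta function for Kleinian groups, *Duke Math. J.* 106 (2001), 321–390.

[22] D. Ruelle, An extension of the theory of Fredholm determinants, *Publ. Math. IHÉS* 72 (1990).

[23] P. Schapira, *Théorie des hyperfonctions*, Lecture Notes in Math. 126, Springer, 1970.

[24] T. Weich, Resonance chains and geometric limits on Schottky surfaces, *Comm. Math. Phys.* 337 (2015), arXiv:1403.7419.
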